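\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\IS}{\mathscr{S}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\SkAlg}{\mathrm{SkAlg}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{On Skein Modules Away from Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Adapting the shifting method of Bellamy and Kuwabara, we prove that the skein module of a compact oriented $3$-manifold has finite length over the skein algebra of its boundary, and that the internal skein module is holonomic. This holds for every connected reductive group, over every field, whenever $q$ is not a root of unity. In particular, Witten's finiteness conjecture is true for all such $q$, with a bound that is exponential in the number of tetrahedra.
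\end{abstract}

\maketitle

\section{Introduction}

Przytycki and Turaev attached to each oriented $3$-manifold $M$ a module spanned by the links in $M$, modulo local relations. More generally, a reductive group $G$ and a parameter $q$ give a skein module $\Sk(M)$, spanned by ribbon graphs coloured by representations of the quantum group. For a surface $\Sigma$, the space $\SkAlg(\Sigma)=\Sk(\Sigma\times[0,1])$ is an algebra. It is a quantum Hamiltonian reduction of a ring $\D_\Sigma$ of $q$-difference operators, the \emph{internal skein algebra}; see \cite{BBJ}, \cite{GJS}. Witten conjectured that the skein module of a closed manifold is finite dimensional for generic $q$. Gunningham, Jordan and Safronov \cite{GJS} proved this in characteristic zero, for transcendental $q$. They expand in $\hbar=\log q$ and apply the theory of deformation quantization modules \cite{KS}. That argument does not reach a value such as $q=2$, or fields of positive characteristic. Nor can its conclusion be specialized, because skein modules over rings of Laurent polynomials need not be finitely generated.\\

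When $M$ has boundary, $\Sk(M)$ is a module over $\SkAlg(\partial M)$. It is the space of invariants in a $\D_{\partial M}$-module $\IS(M)$, the \emph{internal skein module}. Two conjectures extend Witten's to this setting. Detcherry \cite{Det} conjectured, for the Kauffman bracket, that $\Sk(M)$ is finitely generated over $\SkAlg(\partial M)$. Gunningham, Jordan and Safronov conjectured that $\IS(M)$ is holonomic. For generic $q$, Belletti and Detcherry \cite{BD} proved a form of the first conjecture for the Kauffman bracket, and Jordan and Romaidis \cite{JR} proved both for $SL_2$ and $GL_2$. To our knowledge, they have remained open for groups of higher semisimple rank, and also for non-generic $q$.

We prove both statements for all groups and all $q$ other than roots of unity. Here holonomic means finitely generated, of Gelfand--Kirillov dimension at most half that of $\D_{\partial M}$ (see section \ref{sec:skein} for the definitions). Let $G$ be any connected reductive group and $k$ any field, and assume that $q\in k^\times$ is not a root of unity.

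\begin{thm}\label{thm:intro}
Let $M$ be a compact, connected, oriented $3$-manifold with non-empty boundary.
\begin{enumerate}[(i)]
\item The $\D_{\partial M}$-module $\IS(M)$ is holonomic and has finite length.
\item The $\SkAlg(\partial M)$-module $\Sk(M)$ has finite length. In particular, it is finitely generated.
\end{enumerate}
Both lengths are bounded independently of $k$ and $q$.
\end{thm}

For closed manifolds the same estimate gives an explicit form of Witten's conjecture.

\begin{cor}\label{cor:intro}
There is a constant $C_G$, independent of $k$ and $q$, such that
$$
\dim_k \Sk(M)\le C_G^{\,t}
$$
for every closed, connected, oriented $3$-manifold $M$ that has a triangulation with $t$ tetrahedra.
\end{cor}

Exponential growth does occur. For the Kauffman bracket, we obtain the exact range of parameters in which finiteness holds.

\begin{cor}\label{cor:introK}
Let $A\in k^\times$. The Kauffman bracket skein modules over $(k,A)$ of all closed oriented $3$-manifolds are finite dimensional if and only if $A$ is not a root of unity.
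\end{cor}

The method comes from the localization theorem of Bellamy and Kuwabara \cite{BK} for hypertoric varieties, which builds on \cite{KR} and \cite{MVdB}. Their main step is to find a cone of full dimension such that a parameter $\chi$ can be shifted by any $\theta$ in the cone, and shifted back, without loss \cite[Proposition 5.1]{BK}. Each such round trip gives a split epimorphism \cite[Lemma 3.8]{BK}. In skein theory, attaching a $2$-handle along a curve $c$ fixes the eigenvalues of $c$, and an arc crossing $c$ shifts them. We show that the round trip is invertible on the whole dominant cone, and that the maps involved have degree linear in $\theta$. Localization requires only one ray of shifts. We use all of them at once, and count dimensions in the manner of Bernstein \cite{Be}.\\

Section \ref{sec:skein} recalls internal skein modules and computes them for handlebodies. In section \ref{sec:shifting} we construct the shifts and deduce an upper bound on the growth of $\IS(M)$, Theorem \ref{thm:growth}. Corollary \ref{cor:intro} is proved there. Section \ref{sec:holonomic} contains the matching lower bound and the proof of Theorem \ref{thm:intro}. The last section treats the Kauffman bracket.

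\subsection{Convention}
All manifolds are compact and oriented, and $I=[0,1]$. A curve drawn on a surface is framed by that surface. For a curve $b$ in a surface $R$, the framings of $b\times\{t\}$ by $R\times\{t\}$ and by $b\times I$ differ by a quarter turn of the whole ribbon, and we do not distinguish them. No constant in this paper depends on $k$ or $q$.

\section{Skein modules}\label{sec:skein}

\subsection{}\label{sub:category}
Let $G$ be a connected reductive group of dimension $d>0$. Write $\Lambda$ for its weight lattice, $\Lambda^+$ for the dominant weights, $W$ for the Weyl group and $\rho$ for the half-sum of the positive roots. Fix a $W$-invariant, positive definite, rational form on $\Lambda$ for which the short roots of each simple factor have square length $2$. Fix an integer $\ell\ge1$ with $\ell(\Lambda,\Lambda)\subset\Z$. We regard these choices as part of $G$.

Let $v\in k^\times$ be an element that is not a root of unity, and put $q^a=v^{\ell a}$. The group algebra $k[\Lambda]$ has basis $x^\nu$, $\nu\in\Lambda$. For $f\in k[\Lambda]$ and $\xi\in\frac12\Lambda$, we denote by $f(q^{2\xi})$ the image of $f$ under $x^\nu\mapsto q^{2(\nu,\xi)}$. Let $\ch_\lambda$ be the Weyl character of highest weight $\lambda$. Throughout, $\A$ is a $k$-linear ribbon category with the following two properties.
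\begin{enumerate}
\item[(A1)] The category $\A$ is semisimple. Its simple objects $V_\lambda$ are indexed by $\Lambda^+$ and have endomorphism ring $k$. The map $V_\lambda\mapsto\ch_\lambda$ identifies its Grothendieck ring with $\Z[\Lambda]^W$.
\item[(A2)] There are signs $\varepsilon_\lambda$ such that a $0$-framed circle coloured $V_\lambda$, suitably oriented and encircling a strand coloured $V_\mu$, acts on that strand by the scalar $\varepsilon_\lambda\,\ch_\lambda(q^{2(\mu+\rho)})$.
\end{enumerate}
The category $\mathrm{Rep}_q\,G$ of finite dimensional, $\Lambda$-graded representations of the quantum group has both properties; see \cite{APW}, \cite{Ja} for (A1) and \cite[\S 3.3]{BaKi} for the computation in (A2).

Taking $\mu=0$ in (A2) and applying Weyl's formula gives the quantum dimensions
\begin{equation}\label{eq:qdim}
\dim_q V_\lambda=\varepsilon_\lambda\prod_{\alpha>0}\frac{q^{(\lambda+\rho,\alpha)}-q^{-(\lambda+\rho,\alpha)}}{q^{(\rho,\alpha)}-q^{-(\rho,\alpha)}}\neq0 .
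\end{equation}
The undecorated symbol $\dim X$ means the classical dimension, that is, the sum of the coefficients of the character of $X$. It is additive and multiplicative. By Weyl's dimension formula, $(\dim V_\lambda)^2$ is a polynomial in $\lambda$ of degree $d-\operatorname{rank}G$. Comparison with an integral gives a constant $\gamma>0$ such that
\begin{equation}\label{eq:omega}
\omega(m):=\sum_{\lambda\in\Lambda^+,\ |\lambda|\le m}(\dim V_\lambda)^2\sim\gamma\, m^d\qquad(m\to\infty).
\end{equation}
Here $|\lambda|$ is the Euclidean norm and $m$ is a real number. For $X\in\A$, let $|X|$ be the largest norm of a weight in the character of $X$. Then $|V_\lambda|=|\lambda|$, $|X^*|=|X|$ and $|X\otimes Y|\le|X|+|Y|$. For a tuple $\theta=(\theta_i)$ of weights we put $|\theta|=\max_i|\theta_i|$.

\subsection{A projector}
At a root of unity, a circle carrying the Kirby colour kills the non-trivial strands passing through it \cite{Li}. We need a truncated substitute, of linear size.

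\begin{lem}\label{lem:projector}
There is a constant $\kappa\ge1$, depending only on $G$, with the following property. For each $m\ge1$ there is a $k$-linear combination $\Omega_m$ of the colours $V_\lambda$, $|\lambda|\le\kappa m$, such that a $0$-framed circle coloured $\Omega_m$, with either orientation, acts on every $X$ with $|X|\le2m$ as the projection onto the trivial isotypic component.
\end{lem}

\begin{proof}
Let $\{\nu_i\}$ be a basis of $\Lambda$ and put $K_0=2\ell\,(2+|\rho|)\max_i|\nu_i|$. For $w\in W$ and $|\mu|\le2m$, the integer $2\ell(\nu_i,w(\mu+\rho))$ has absolute value at most $K_0m$. Set
$$
p=\prod_i\ \prod_{\substack{a\in\Z,\ |a|\le K_0m\\ a\neq2\ell(\nu_i,\rho)}}(x^{\nu_i}-v^a).
$$
Since $v$ is not a root of unity, $p(q^{2\rho})\neq0$. Let $\mu\in\Lambda^+$ with $|\mu|\le2m$. Then $p(q^{2w(\mu+\rho)})=0$ unless $w(\mu+\rho)=\rho$, and this equality forces $w=1$ and $\mu=0$. Hence the $W$-invariant element
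$$
f_m=p(q^{2\rho})^{-1}\sum_{w\in W}w(p)
$$
satisfies $f_m(q^{2(\mu+\rho)})=\delta_{\mu,0}$ for all such $\mu$.

The weights occurring in $f_m$ have norm at most $\kappa m$, where $\kappa=1+(2K_0+1)\sum_i|\nu_i|$. The Weyl characters are unitriangular with respect to the orbit sums, and all weights of $\ch_\lambda$ have norm at most $|\lambda|$. Thus $f_m=\sum_{|\lambda|\le\kappa m}u_\lambda\ch_\lambda$ with $u_\lambda\in k$. By (A2), the combination $\Omega_m=\sum\varepsilon_\lambda u_\lambda V_\lambda$ acts as required on simple objects. Encircling is a natural transformation, so it does so on all $X$ with $|X|\le 2m$. Reversing the circle amounts to replacing $X$ by $X^*$.
\end{proof}

\subsection{Internal skein modules}\label{sub:internal}
We follow \cite{GJS}, allowing several marked discs. A \emph{gated manifold} is a $3$-manifold $Y$ with disjoint discs $\mathbb D_1,\dots,\mathbb D_s\subset\partial Y$, called gates. A \emph{graph} in $Y$ is an $\A$-coloured ribbon graph whose endpoints, or \emph{legs}, lie in the gates. Linear combinations of graphs are considered up to isotopy and up to the relations that hold inside a ball under the Reshetikhin--Turaev functor \cite{Tu}. The graphs without legs span $\Sk(Y)$.

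Let $\B$ be the semisimple category of arbitrary direct sums of the objects $V_{\lambda_1}\boxtimes\dots\boxtimes V_{\lambda_s}$, with unit $\one$. The function $\dim$ extends to $\B$. For $X=X_1\boxtimes\dots\boxtimes X_s$, let $\Sk(Y;X)$ be the span of the graphs with a single incoming leg at each gate $\mathbb D_p$, coloured $X_p$. This is a contravariant functor of $X$.

\begin{defn}
The \emph{internal skein module} of $Y$ is the object $\IS(Y)\in\B$ with $\Hom_\B(X,\IS(Y))=\Sk(Y;X)$.
\end{defn}

In particular, $\Sk(Y)=\Hom_\B(\one,\IS(Y))$. Several legs on one gate can be merged into a leg coloured by their tensor product. Thus every graph defines a morphism $X\to\IS(Y)$, where $X$ is the product of its legs. Attaching a further graph inside a collar of the gates precomposes this morphism with a morphism of $\B$. In particular, the image of a graph in $\IS(Y)$ does not depend on how its legs are merged.

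Let $R$ be $\partial Y$ with the interiors of the gates removed, and fix an interval $J_p\subset\partial\mathbb D_p$ for each $p$. The manifold $R\times I$ has gates $J_p\times I$, and stacking makes $\IS(R\times I)$ an algebra in $\B$. Its unit is the empty graph. Gluing $R\times I$ to $Y$ along $R\times\{0\}$ does not change $Y$, and makes $\IS(Y)$ a left module over this algebra. In a product $y\cdot x$, the graph $y$ lies above $x$. For subobjects, $U\cdot U'$ denotes the image of $U\otimes U'$.

\subsection{Handlebodies}
A \emph{cut system} for a gated manifold $H$ is a set of disjoint, properly embedded discs $\Delta_1,\dots,\Delta_N$ that miss the gates and cut $H$ into balls, each containing exactly one gate. A handlebody of genus $h$ with $s\ge1$ gates has one: take $h$ meridian discs, and a disc parallel to each gate except the first. Every cut system of such a handlebody has $N=h+s-1$ discs.

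The \emph{weight} of a graph at $\Delta_i$ is the sum of $|X|$ over the colours $X$ of its intersection points with $\Delta_i$. For $\mathbf m=(m_1,\dots,m_N)$, let $F_{\mathbf m}\IS(H)$ be the sum of the images of the graphs that have weight at most $m_i$ at each $\Delta_i$. We abbreviate $F_{(m,\dots,m)}$ to $F_m$.

In each ball, join the gate by a braid to the centres of the copies of the $\Delta_i$ in the boundary of that ball. These braids fit together into arcs $a_1,\dots,a_N$, where $a_i$ crosses $\Delta_i$ once. For $\theta\in(\Lambda^+)^N$, let $a_\theta$ be the graph in which $a_i$ is coloured $V_{\theta_i}$, and let $P_\theta$ be the product of its legs. Then $\dim P_\theta=\prod_i(\dim V_{\theta_i})^2$. The next lemma is standard; compare \cite{BBJ}.

\begin{lem}\label{lem:handlebody}
The graphs $a_\theta$ define an isomorphism $\bigoplus_\theta P_\theta\simeq\IS(H)$. It identifies $F_{\mathbf m}\IS(H)$ with the sum of those $P_\theta$ for which $|\theta_i|\le m_i$ for all $i$. Hence
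$$
\dim F_{\mathbf m}\IS(H)=\prod_{i=1}^N\omega(m_i).
$$
\end{lem}

\begin{proof}
We use Walker's gluing law (\cite{Wa}, see also \cite[\S2]{GJS}) along a disc. For a semisimple category it says that a skein module is the direct sum, over $\lambda\in\Lambda^+$, of the skein modules of the cut manifold with one strand $V_\lambda$ ending on the two copies of the disc. In one direction the isomorphism is gluing. In the other, one merges the strands crossing the disc and decomposes their tensor product into simple objects.

Apply this to every $\Delta_i$, and write $P_\theta=P_{\theta,1}\boxtimes\dots\boxtimes P_{\theta,s}$. The skein module of a ball is a space of morphisms in $\A$, so
$$
\Sk(H;X)=\bigoplus_\theta\bigotimes_{p=1}^s\Hom_\A(X_p,P_{\theta,p})=\bigoplus_\theta\Hom_\B(X,P_\theta).
$$
This is the first claim. If strands have total weight at most $m_i$, then their tensor product contains only objects $V_\lambda$ with $|\lambda|\le m_i$. Conversely, $a_\theta$ has weight $|\theta_i|$ at $\Delta_i$. The second claim follows.
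\end{proof}

\subsection{The internal skein algebra}\label{sub:algebra}
Let $M$ be a $3$-manifold with exactly one gate on each boundary component. Let $g$ be the sum of the genera of these components, and let $R$ be $\partial M$ with the interiors of the gates removed. The \emph{internal skein algebra} of $\partial M$ is $\D=\D_{\partial M}:=\IS(R\times I)$.

Choose disjoint arcs $\beta_1,\dots,\beta_{2g}$ that end on $\partial R$ outside the intervals $J_p$ and cut each component of $R$ into a disc. The discs $\beta_i\times I$ form a cut system for $R\times I$. We may take the $a_i$ to be disjoint arcs in $R$, with ends on the $J_p$. Weights add under stacking, so Lemma \ref{lem:handlebody} gives
\begin{equation}\label{eq:filtD}
F_m\D=\bigoplus_{|\theta|\le m}P_\theta,\qquad F_m\D\cdot F_{m'}\D\subset F_{m+m'}\D,\qquad\dim F_m\D=\omega(m)^{2g}.
\end{equation}
All $\D$-modules are taken in $\B$.

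\begin{defn}
A $\D$-module is \emph{holonomic} if it is generated by a finite dimensional subobject $U$ such that $\dim(F_m\D\cdot U)=O(m^{gd})$.
\end{defn}

\begin{remark}
This agrees with the description in the introduction. Indeed, $a_\theta\cdot a_{\theta'}$ consists of the arcs $a_i$ coloured $V_{\theta_i}\otimes V_{\theta_i'}$, so $P_\theta\cdot P_{\theta'}\supset P_{\theta+\theta'}$. The monoid $(\Lambda^+)^{2g}$ is the set of lattice points of a rational polyhedral cone. It therefore has a finite generating set, and each $\theta$ is a sum of $O(1+|\theta|)$ generators. Hence there are constants $m_0$ and $C$ with $F_m\D\subset(F_{m_0}\D)^{\lceil Cm\rceil}$ for $m\ge1$. So the filtration $F$ computes Gelfand--Kirillov dimension, and that of $\D$ is $2gd$.
\end{remark}

\section{Shifting}\label{sec:shifting}

We now show that each $2$-handle lowers the order of growth of an internal skein module by $d$.

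\subsection{The topological setup}\label{sub:setup}
Let $M$ be connected, with $s\ge1$ boundary components of total genus $g$, and one gate on each of them. Since $\partial M\ne\emptyset$, we can obtain $M$ from a handlebody $H$, of genus $h$ say, by attaching $2$-handles along disjoint curves $c_1,\dots,c_r\subset\partial H$. We may assume that the gates lie in $\partial H$, away from the handles. The inclusion induces a morphism
$$
\pi:\IS(H)\longrightarrow\IS(M).
$$
It is surjective, because a graph can be moved off the cocores of the $2$-handles.

The components of $\partial H\setminus\bigcup_jc_j$ correspond to those of $\partial M$, so each contains one gate. In each component, join the interval $J_p$ to all the boundary circles by disjoint arcs. Connecting these across the $c_j$ gives disjoint arcs $b_1,\dots,b_r\subset\partial H$, with ends on the $J_p$, such that $b_j$ crosses $c_j$ once and misses $c_i$ for $i\neq j$.

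Fix a cut system $\Delta_1,\dots,\Delta_N$ of $H$, transverse to these curves, and put
$$
n_i=1+\#\Bigl(\partial\Delta_i\cap\bigcup_j(b_j\cup c_j)\Bigr).
$$
The Euler characteristic of $M$ is $1-h+r$. It is also half that of $\partial M$, which is $s-g$. Therefore
\begin{equation}\label{eq:euler}
N-r=h+s-1-r=g .
\end{equation}

\subsection{The growth estimate}

\begin{thm}\label{thm:growth}
For all $a\ge0$ and $m\ge1$,
\begin{equation}\label{eq:growth}
\omega(m)^r\,\dim\pi(F_a\IS(H))\le\prod_{i=1}^N\omega(a+\kappa n_im).
\end{equation}
Consequently:
\begin{enumerate}[(i)]
\item There is a constant $C$ such that $\dim\pi(F_a\IS(H))\le Ca^{gd}$ for all $a\ge1$.
\item If $g=0$ then $\dim\IS(M)\le\prod_{i=1}^N(\kappa n_i)^d$.
\end{enumerate}
\end{thm}

To prove this we introduce the shifts. For $\theta\in(\Lambda^+)^r$, let $b_\theta$ be the graph in which $b_j$ is coloured $V_{\theta_j}$, and let $\bar b_\theta$ be the same graph with all orientations reversed. Write $E_\theta$ and $\bar E_\theta$ for the products of their legs. Put
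$$
\mathsf E_m=\bigoplus_{|\theta|\le m}E_\theta,\qquad\text{so that}\qquad\dim\mathsf E_m=\omega(m)^r .
$$
Let $z_m$ be the union of the curves $c_j$, each coloured $\Omega_m$. All these graphs are drawn on $\partial H$, so they act on $\IS(H)$. Define
$$
\Phi_m:\mathsf E_m\otimes\IS(H)\longrightarrow\IS(H)
$$
to be the action of $b_\theta\cdot z_m$ on the summand $E_\theta\otimes\IS(H)$.

\begin{prop}\label{prop:shift}
There is a morphism $\Psi_m:\IS(H)\to\mathsf E_m\otimes\IS(M)$ such that $\Psi_m\circ\Phi_m=\id_{\mathsf E_m}\otimes\pi$.
\end{prop}

We postpone the proof to (\ref{sub:proofshift}) and first draw the consequences.

\begin{proof}[Proof of Theorem \ref{thm:growth}]
The colours in $b_\theta\cdot z_m$ have norm at most $\kappa m$. Hence multiplication by this element raises the weight at $\Delta_i$ by at most $\kappa n_im$. So $\Phi_m$ maps $\mathsf E_m\otimes F_a\IS(H)$ into $F_{\mathbf m}\IS(H)$, where $m_i=a+\kappa n_im$. By Proposition \ref{prop:shift},
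$$
\Psi_m\bigl(F_{\mathbf m}\IS(H)\bigr)\supset\mathsf E_m\otimes\pi(F_a\IS(H)).
$$
Comparing dimensions and using Lemma \ref{lem:handlebody} gives (\ref{eq:growth}).

For (i), take $m=a$ and use (\ref{eq:omega}) and (\ref{eq:euler}). For (ii), we have $N=r$. Fix $a$ and let $m\to\infty$. By (\ref{eq:omega}), the ratio $\omega(a+\kappa n_im)/\omega(m)$ tends to $(\kappa n_i)^d$. Thus $\dim\pi(F_a\IS(H))\le\prod_i(\kappa n_i)^d$ for every $a$. These subobjects exhaust $\IS(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
Let $H$ and $M^\circ$ be regular neighbourhoods of the $1$-skeleton and the $2$-skeleton of the triangulation. Then $M^\circ$ is obtained from $H$ by attaching a $2$-handle for each of the $2t$ triangles, and $\partial M^\circ$ consists of $t$ spheres. Hence $g=0$ and $N=r=2t$. The map $\Sk(M^\circ)\to\Sk(M)$ is surjective, so $\dim_k\Sk(M)\le\dim\IS(M^\circ)$.

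The curves $c_j$ cut $\partial H$ into four-holed spheres, one in each tetrahedron. Use the same model in every tetrahedron for the gate and the four arcs leaving it. To connect two such arcs across $c_j$, run less than once around $c_j$. As cut system, take the meridian discs of the edges outside a spanning tree, together with a disc parallel to each gate except the first. Each $c_j$ meets the meridians of the edges in three points. Each $b_j$ meets the boundaries of all the discs in a universally bounded number of points. Therefore $\sum_in_i\le C_0N$ for a universal constant $C_0$. By the inequality of arithmetic and geometric means, $\prod_in_i\le C_0^N$. Theorem \ref{thm:growth} (ii) now gives $\dim_k\Sk(M)\le(\kappa C_0)^{2dt}$.
\end{proof}

\subsection{Proof of the proposition}\label{sub:proofshift}
We isolate the local computation, since it is needed again in section \ref{sec:holonomic}. Let $Y$ be a gated manifold containing the following.
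\begin{enumerate}[(a)]
\item Disjoint rectangles $B_1,\dots,B_r$. Each meets $\partial Y$ exactly in its two short sides, and these lie in the gates.
\item Disjoint discs $C_1,\dots,C_r$. The disc $C_j$ misses $B_i$ for $i\neq j$. It crosses $B_j$ in a single arc, which is parallel to the short sides and lies in the interior of $C_j$.
\item A graph $x$, disjoint from the rectangles and the discs.
\end{enumerate}
Let $\theta,\theta'\in(\Lambda^+)^r$ with $|\theta|,|\theta'|\le m$. Orient the two long sides of $B_j$ oppositely, and colour them $V_{\theta_j}$ and $V_{\theta'_j}$. Colour $\partial C_j$ by $\Omega_m$. Let $y$ be the union of all these curves with $x$.

\begin{lem}\label{lem:roundtrip}
If $\theta\neq\theta'$ then $y=0$. If $\theta=\theta'$ then $y$ equals $\prod_j(\dim_qV_{\theta_j})^{-1}$ times the union of $x$ with $2r$ small caps, one along each short side.
\end{lem}

\begin{proof}
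The disc $C_j$ meets the rest of $y$ only in the two long sides of $B_j$. So $\partial C_j$ is a $0$-framed circle around two parallel strands. Their tensor product $V_{\theta_j'}^*\otimes V_{\theta_j}$ has norm at most $2m$. By Lemma \ref{lem:projector}, the circle can be replaced by the projection onto the trivial isotypic component. This projection is zero if $\theta_j\neq\theta'_j$. Otherwise it is $(\dim_qV_{\theta_j})^{-1}$ times an evaluation followed by a coevaluation, where we use (\ref{eq:qdim}). In that case the long sides of $B_j$ are cut and rejoined into two hairpins, one in each half of $B_j$. Nothing else meets $B_j$, so the hairpins retract along it to the short sides.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shift}]
Let $x$ be a graph in $H$ and let $|\theta|,|\theta'|\le m$. We compute
$$
\pi(\bar b_{\theta'}\cdot b_\theta\cdot z_m\cdot x).
$$
Place $z_m$, $b_\theta$ and $\bar b_{\theta'}$ at heights $\frac14$, $\frac12$ and $\frac34$ in the collar glued to $H$. The $2$-handles are attached at height $1$. Put $B_j=b_j\times[\frac12,\frac34]$, and let $C_j$ be the union of $c_j\times[\frac14,1]$ with the core of the $j$-th handle. The framing of $c_j\times\{\frac14\}$ is the one given by $C_j$. Conditions (a) and (b) hold by the choice of the $b_j$. Condition (c) holds because $x$ lies below the collar. So Lemma \ref{lem:roundtrip} applies.

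When $\theta=\theta'$, the resulting caps join each leg of $b_\theta$ to the leg of $\bar b_\theta$ directly above it. They lie next to $J_p\times[\frac12,\frac34]$, away from the legs of $x$. Together with the scalar in the lemma, they define a morphism
\begin{equation}\label{eq:pairing}
\mathsf{ev}_\theta:\bar E_\theta\otimes E_\theta\longrightarrow\one .
\end{equation}
Up to a non-zero scalar, this is a braid followed by a tensor product of evaluation maps, so it is a non-degenerate pairing. Thus the action of $\bar b_{\theta'}\cdot b_\theta\cdot z_m$, followed by $\pi$, is
\begin{equation}\label{eq:roundtrip}
\delta_{\theta,\theta'}\ \mathsf{ev}_\theta\otimes\pi\ :\ \bar E_{\theta'}\otimes E_\theta\otimes\IS(H)\longrightarrow\IS(M).
\end{equation}

Let $\mathsf{coev}_\theta:\one\to E_\theta\otimes\bar E_\theta$ be the copairing of $\mathsf{ev}_\theta$. Define the $\theta$-component of $\Psi_m$ to be
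$$
\IS(H)\xrightarrow{\ \mathsf{coev}_\theta\otimes\id\ }E_\theta\otimes\bar E_\theta\otimes\IS(H)\xrightarrow{\ \id\otimes\pi(\bar b_\theta\,\cdot\,-)\ }E_\theta\otimes\IS(M).
$$
Then (\ref{eq:roundtrip}) and the identity $(\id\otimes\mathsf{ev}_\theta)\circ(\mathsf{coev}_\theta\otimes\id)=\id_{E_\theta}$ give $\Psi_m\circ\Phi_m=\id\otimes\pi$.
\end{proof}

\begin{remark}
Here is the comparison with \cite{BK}. The coloured curves $c_j$ generate a commutative algebra, which replaces the enveloping algebra of the torus. The map $\pi$ specializes it at the weight $\chi=(\rho,\dots,\rho)$, because each $c_j$ bounds a disc in $M$. The graphs $b_\theta$ and $\bar b_\theta$ replace the shift bimodules, and (\ref{eq:roundtrip}) replaces the relation $\chi\leftarrow\chi+\theta$. The walls are the zeros of the factors in (\ref{eq:qdim}), and shifts in the dominant cone never meet them.
\end{remark}

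\section{Holonomicity}\label{sec:holonomic}

\subsection{}
We keep the notation of (\ref{sub:algebra}). A \emph{filtration} on a $\D$-module $\M$ will mean an increasing, exhaustive family of finite dimensional subobjects $F_m\M$, $m\ge0$, such that $F_m\D\cdot F_{m'}\M\subset F_{m+m'}\M$. We do not assume that $\M$ is finitely generated.

To pass from growth to finite length we need Bernstein's inequality. It follows from a quantitative form of the simplicity of $\D$, which is proved in (\ref{sub:proofsimple}).

\begin{prop}\label{prop:simple}
There is a constant $K$ such that, for every $m\ge1$ and every non-zero subobject $U\subset F_m\D$, the unit $\one\subset\D$ lies in $F_{Km}\D\cdot U\cdot F_{Km}\D$.
\end{prop}

The deduction of the next statement is Joseph's argument for the Weyl algebra, in the general form used in \cite{Bav} and \cite{AHJ}.

\begin{cor}\label{cor:bernstein}
Every non-zero filtered $\D$-module $\M$ satisfies
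$$
\liminf_{m\to\infty}\frac{\dim F_m\M}{m^{gd}}\ \ge\ \delta:=\frac{\gamma^g}{(K+1)^{gd}} .
$$
\end{cor}

\begin{proof}
Choose $a$ with $F_a\M\neq0$. For $m\ge1$, the action defines a morphism
$$
F_m\D\longrightarrow F_{a+(K+1)m}\M\otimes(F_{a+Km}\M)^* .
$$
Its kernel $U$ annihilates $F_{a+Km}\M$. Hence $F_{Km}\D\cdot U\cdot F_{Km}\D$ annihilates $F_a\M$, and Proposition \ref{prop:simple} forces $U=0$. By (\ref{eq:filtD}),
$$
\omega(m)^{2g}\le\bigl(\dim F_{a+(K+1)m}\M\bigr)^2 .
$$
Now apply (\ref{eq:omega}).
\end{proof}

\subsection{The main results}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Write $M$ as in (\ref{sub:setup}). The $2$-handles meet $\partial M$ in discs. After an isotopy, the arcs $a_1,\dots,a_{2g}$ of (\ref{sub:algebra}) avoid these discs, and so lie in $\partial H$. The graphs $a_\theta$ then act on $\IS(H)$ as well as on $\IS(M)$, compatibly with $\pi$. Let $L\ge1$ bound the number of points in which $\bigcup_ia_i$ meets any one disc of the cut system of $H$. For $|\theta|\le m$, the graph $a_\theta$ raises each weight by at most $Lm$. By (\ref{eq:filtD}),
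$$
F_m\IS(M):=\pi(F_{Lm}\IS(H))
$$
is therefore a filtration of the $\D$-module $\IS(M)$. Theorem \ref{thm:growth} (i) gives a constant $C'$ with $\dim F_m\IS(M)\le C'm^{gd}$ for $m\ge1$.

Let $0=\M_0\subsetneq\M_1\subsetneq\dots\subsetneq\M_l$ be submodules of $\IS(M)$. Filter $\M_i/\M_{i-1}$ by the images of $\M_i\cap F_m\IS(M)$. Then
$$
\sum_{i=1}^l\dim F_m(\M_i/\M_{i-1})\le\dim F_m\IS(M)\le C'm^{gd},
$$
and Corollary \ref{cor:bernstein} gives $l\le C'/\delta$. So $\IS(M)$ has length at most $C'/\delta$. In particular, it is generated by $F_a\IS(M)$ for some $a$. Since $F_m\D\cdot F_a\IS(M)\subset F_{m+a}\IS(M)$, it is holonomic. This proves (i).

Write $(-)^{\mathrm{inv}}$ for the trivial isotypic component. The algebra $\D^{\mathrm{inv}}=\SkAlg(R)$ acts on $\IS(M)^{\mathrm{inv}}=\Sk(M)$ through the surjection $\SkAlg(R)\to\SkAlg(\partial M)$. Let $Q\subset\Sk(M)$ be a submodule, viewed as a subobject of $\IS(M)$. It is a sum of copies of $\one$, so $(\D\otimes Q)^{\mathrm{inv}}=\D^{\mathrm{inv}}\otimes Q$. Since $\B$ is semisimple,
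$$
(\D\cdot Q)^{\mathrm{inv}}=\D^{\mathrm{inv}}\cdot Q=Q .
$$
Hence $Q\mapsto\D\cdot Q$ preserves strict inclusions, and $\Sk(M)$ also has length at most $C'/\delta$. Neither $C'$ nor $\delta$ depends on $k$ or $q$.
\end{proof}

By Corollary \ref{cor:bernstein}, the Gelfand--Kirillov dimension of $\IS(M)$ is exactly $gd$ unless $\IS(M)=0$.

The annihilator of the empty graph in $\SkAlg(\partial M)$ is the peripheral ideal of Frohman, Gelca and LoFaro \cite{FGL}. For link complements, the Kauffman bracket and generic $q$, it was shown to be non-zero in \cite{BD}. This extends as follows.

\begin{cor}
If $g>0$ then every element of $\Sk(M)$ has a non-zero annihilator in $\SkAlg(\partial M)$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:intro}, it is enough to show that $\SkAlg(\partial M)$ has infinite length as a left module over itself. Let $H'$ be a union of handlebodies with boundary $\partial M$. Let $c$ be a non-separating meridian, and let $y_\mu\in\Sk(H')$ be a dual longitude coloured $V_\mu$. By Lemma \ref{lem:handlebody}, $y_\mu\neq0$. The curve $c$, suitably oriented and coloured $\Omega_m$, multiplies $y_\mu$ by $f_m(q^{2(\mu+\rho)})$, with $f_m$ as in the proof of Lemma \ref{lem:projector}.

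Let $I_m$ be the left ideal annihilating all $y_\mu$ with $0<|\mu|\le2m$. The coloured curve lies in $I_m$. Since $q$ is not a root of unity, the points $q^{2(\mu+\rho)}$, $0\neq\mu\in\Lambda^+$, are Zariski dense in $\operatorname{Spec}k[\Lambda]$. As $f_m\neq0$, the coloured curve does not lie in $I_{m'}$ for large $m'$. So the descending chain $(I_m)$ does not stabilize.
\end{proof}

\subsection{}\label{sub:proofsimple}
It remains to prove Proposition \ref{prop:simple}. The point is that $R\times I$ is itself a union of handlebodies, whose meridians can be built from left and right multiplications.

\begin{proof}[Proof of Proposition \ref{prop:simple}]
Let $Z_m:\D\to\D$ be the morphism that adds to a graph the $2g$ curves $\partial(\beta_i\times I)$, each coloured $\Omega_m$, in a thin collar of the boundary of $R\times I$.

\medskip
\noindent\textbf{Claim 1.} If $0\neq U\subset F_m\D$ then $\one\subset Z_m(F_m\D\cdot U)$.

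\medskip
Let $\bar a_\theta$ be $a_\theta$ with its orientations reversed, and let $\bar P_\theta$ be the product of its legs. Let $|\theta|,|\theta'|\le m$. Apply Lemma \ref{lem:roundtrip} to the rectangles $a_i\times[\frac13,\frac23]$, the discs $\beta_i\times I$ and the empty graph. As in the proof of Proposition \ref{prop:shift}, the morphism
$$
Z_m(\bar a_{\theta'}\cdot a_\theta):\bar P_{\theta'}\otimes P_\theta\longrightarrow\D
$$
is zero for $\theta\neq\theta'$. For $\theta=\theta'$ it is a non-degenerate pairing with values in $\one\subset\D$.

By (\ref{eq:filtD}), the projection $U\to P_\theta$ is non-zero for some $\theta$ with $|\theta|\le m$. For this $\theta$, the morphism $Z_m(\bar a_\theta\cdot-):\bar P_\theta\otimes U\to\D$ is non-zero and takes values in $\one$. Its image is therefore $\one$. The image of $\bar a_\theta$ lies in $F_m\D$, so the claim follows.

\medskip
\noindent\textbf{Claim 2.} There is a constant $K'$ such that $Z_m(U')\subset F_{K'm}\D\cdot U'\cdot F_{K'm}\D$ for every subobject $U'\subset\D$.

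\medskip
Each component of $R$ has a single boundary circle. So we can choose longer intervals $J'_p\supset J_p$ in $\partial R$ that contain the endpoints of all the $\beta_i$. Enlarging the gates from $J_p\times I$ to $J_p'\times I$ induces an isomorphism of internal skein algebras. Its inverse slides the legs along $J'_p$ into $J_p$.

For $\lambda\in(\Lambda^+)^{2g}$, let $\beta_\lambda$ be the union of the arcs $\beta_i$, coloured $V_{\lambda_i}$, and let $\bar\beta_\lambda$ be its reverse. These are graphs for the larger gates. After their ends are slid into the $J_p$, the underlying arcs meet the cut system in a fixed number of points. Hence there is a constant $K'$ such that the images of $\beta_\lambda$ and $\bar\beta_\lambda$ lie in $F_{K'm}\D$ whenever $|\lambda|\le\kappa m$.

Let $u:X\to\D$ be a linear combination of graphs, with legs in the smaller gates, whose image lies in $U'$. The curve $\partial(\beta_i\times I)$ consists of $\beta_i\times\{1\}$, which lies above $u$, of $\beta_i\times\{0\}$, which lies below $u$, and of two vertical segments. The vertical segments lie along the larger gates. So the union of $u$ with these curves, coloured by $\lambda$, is obtained from $\beta_\lambda\cdot u\cdot\bar\beta_\lambda$ by attaching a graph in a collar of the gates. By (\ref{sub:internal}), its image is contained in that of $\beta_\lambda\cdot u\cdot\bar\beta_\lambda$. Finally, $Z_m(u)$ is a linear combination of such unions with $|\lambda|\le\kappa m$. This proves the claim.

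\medskip
Apply Claim 2 to $U'=F_m\D\cdot U$. Together with Claim 1, this gives the proposition with $K=K'+1$.
\end{proof}

\section{The Kauffman bracket skein module}

\subsection{}
For $A\in k^\times$, the Kauffman bracket skein module $K_A(M)$ is spanned by the framed links in $M$. A crossing equals $A$ times one smoothing plus $A^{-1}$ times the other, and a trivial circle equals $-A^2-A^{-2}$.

Assume that $A$ is not a root of unity. Then all Jones--Wenzl idempotents exist, and $K_A(M)=\Sk(M)$, where $\A$ is the additive and idempotent completion of the Temperley--Lieb category; see \cite{Li}, \cite{Tu}. This category satisfies (A1) and (A2) with $G=SL_2$, $v=A$, $q=A^2$ and $\varepsilon_n=(-1)^n$. So all the results above apply to $K_A(M)$.

\subsection{An explicit bound}
A plain circle $z$ acts on the $j$-th Jones--Wenzl idempotent by $z_j=-A^{2j+2}-A^{-2j-2}$. These scalars are distinct. Let $n$ be the largest colour of norm at most $2m$. In Lemma \ref{lem:projector} we can then take
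$$
\Omega_m=\prod_{j=1}^{n}\frac{z-z_j}{z_0-z_j}.
$$
This involves only the colours $0,\dots,n$, so $\kappa=2$ is admissible.

\begin{thm}\label{thm:kauffman}
Let $M$ be closed, with a Heegaard diagram $(\partial\Delta_1,\dots,\partial\Delta_h;\,c_1,\dots,c_h)$. Choose arcs $b_j$ and define $n_1,\dots,n_h$ as in (\ref{sub:setup}). If $A$ is not a root of unity then
$$
\dim_kK_A(M)\le8^h(n_1\cdots n_h)^3 .
$$
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:growth} (ii) to the complement of a ball in $M$, with $s=1$, $N=h$, $d=3$ and $\kappa=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:introK}]
One implication is Theorem \ref{thm:kauffman}. For the other, Hoste and Przytycki \cite{HP2} showed that the skein module of $S^1\times S^2$ over $\Z[A^{\pm1}]$ is
$$
\Z[A^{\pm1}]\oplus\bigoplus_{i\ge1}\Z[A^{\pm1}]/(1-A^{2i+4}).
$$
If $A\in k^\times$ is a root of unity then infinitely many summands survive the base change to $k$.
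\end{proof}

\begin{remark}
The bound in Corollary \ref{cor:intro} cannot be made subexponential. Over $\Q(A)$, the skein module of $\mathbb{RP}^3$ has dimension $2$ by \cite{HP1}, and dimensions multiply under connected sum by \cite{Pr}. So the connected sum of $n$ copies of $\mathbb{RP}^3$ has a skein module of dimension $2^n$. It can be triangulated with $O(n)$ tetrahedra.
\end{remark}

We end with two questions that our method leaves open. It bounds $\dim K_A(M)$ uniformly away from roots of unity, but does not show that this dimension is constant there. It also does not address the stronger form of the conjecture in \cite{Det}, in which $\SkAlg(\partial M)$ is replaced by a finite collection of commutative subalgebras generated by disjoint curves.

\end{document}
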